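\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\O}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\vp}{\varpi}
\newcommand{\La}{\Lambda}
\newcommand{\ta}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Overconvergence of Partially Proper Adic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Huber's and Kiehl's notions of (partial) properness agree for all locally finite type morphisms of locally noetherian analytic adic spaces. This was known for rigid spaces over a field. The proof also applies to smooth morphisms over perfectoid bases, and it gives a non-archimedean version of Siu's theorem on Stein neighborhoods.
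\end{abstract}
\maketitle

\section{Introduction}

In \cite{Ki1}, Kiehl called a separated morphism $X\to Y$ to an affinoid proper if $X$ has two finite affinoid coverings $\{U_i\}$ and $\{V_i\}$ with $U_i\Subset_Y V_i$. This notation means that some closed immersion of $V_i$ into a unit polydisc over $Y$ sends $U_i$ into the open polydisc. Allowing infinite coverings gives partial properness in the sense of Kiehl. Later, Huber \cite[\S1.3]{H2} defined proper and partially proper morphisms of adic spaces by conditions that amount to a valuative criterion. Huber's conditions are easier to check, while Kiehl's coverings are what analytic arguments use. It is elementary that Kiehl's conditions imply Huber's. The converse requires constructing affinoids from a hypothesis that only involves valuations. \smallskip

For rigid spaces over a discretely valued field, the converse follows from a theorem of L\"utkebohmert \cite{L}; see \cite[Remark 1.3.19]{H2}. Temkin \cite{T1,T2} proved it for analytic spaces over any non-archimedean field. These results do not reach many bases that are now in common use, such as the analytic locus of $\Spa \mathbf Z_p[[T]]$, the Fargues--Fontaine curve, or a perfectoid space. To our knowledge, the comparison has remained open for general adic spaces. For instance, Abe and Lazda \cite{AL} define proper pushforwards for all partially proper morphisms, but they construct the trace map under the additional assumption of partial properness in the sense of Kiehl. \smallskip

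We settle this problem. Let $Y=\Spa(A,A^+)$ for a sheafy Tate pair $(A,A^+)$. A {\it chart} is an open affinoid that is a closed subspace of a unit polydisc over $Y$ with pseudo-coherent ring of functions (see Definition~\ref{defn:chart}). Pseudo-coherence is automatic when $A$ is strongly noetherian.

\begin{thm}\label{thm:intro}(Theorem~\ref{thm:main}) Let $X$ be a partially proper adic space over $Y$ that is covered by charts. Then every chart $U\subset X$ is a Weierstrass domain in a chart $V\subset X$ such that $U\Subset_Y V$.
\end{thm}

\begin{cor}(Corollary~\ref{cor:kiehl}) A locally finite type morphism of locally noetherian analytic adic spaces is proper (resp.\ partially proper) in the sense of Huber if and only if it is so in the sense of Kiehl.
\end{cor}

\begin{cor}(Remark~\ref{rmk:examples} and Theorem~\ref{thm:intro}) Let $A$ be perfectoid or, more generally, sousperfectoid. Then every smooth proper (resp.\ partially proper) adic space over $Y$ is proper (resp.\ partially proper) in the sense of Kiehl.
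\end{cor}

Theorem~\ref{thm:intro} produces affinoid neighborhoods of the closure $\ov U$. The same method produces neighborhoods of Zariski-closed subspaces. This gives an analogue of the theorem of Siu \cite{Siu} in complex geometry, which seems to be new even for rigid spaces over a field.

\begin{thm}(Theorems~\ref{thm:affinoid} and~\ref{thm:stein}) Let $A$ be strongly noetherian, $X$ a quasi-separated adic space locally of finite type over $Y$, and $Z\subset X$ a Zariski-closed subspace. If $Z$ is affinoid (resp.\ Stein over $Y$), then it has a fundamental system of open neighborhoods that are affinoid (resp.\ Stein over $Y$).
\end{thm}

As in Temkin's work, the basic step is to glue two affinoids along a Laurent domain by a Cartan-type approximation. Over a general base there are two difficulties. \smallskip

The first is that we have neither a noetherian formal model nor the reduction theory of affinoid algebras over a field. We replace them by an induction over the rational subsets of Huber's compactification of $U$. The second is that the neighborhoods have to shrink as the approximations improve, so the precision needed for gluing must not depend on the neighborhood. We show that a congruence modulo a fixed pseudo-uniformizer is always enough (Theorem~\ref{thm:gluing}). To obtain this congruence we work with uncompleted rational localizations, a device also used in the sheafiness proofs of \cite{H1} and \cite{Z}. There each estimate is a finite polynomial identity, so it already holds on some member of a shrinking family of neighborhoods. \smallskip

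Some consequences of Kiehl's definition have been generalized by methods that avoid relatively compact coverings; an example is the finiteness of coherent cohomology in \cite{FK}. We do not use those results. Over a non-noetherian base, we make no claim about finite type morphisms that are not locally pseudo-coherent.

\section{Charts and Coordinates}

We fix a complete sheafy Tate pair $(A,A^+)$, a ring of definition $A_0\subset A^+$, and a pseudo-uniformizer $\vp\in A_0$. We put $Y=\Spa(A,A^+)$, and $X$ always denotes a quasi-separated adic space over $Y$. Tuples of functions are finite, and inequalities and congruences for tuples are read entry by entry. If $V$ is affinoid and $x$ is a tuple in $\O(V)$, the rational subset $V\{|x|\le1\}$ is called a {\it Weierstrass domain}.

\begin{rmk}\label{rmk:standard} We use the following standard facts; see \cite{H1} and \cite[Lecture 1]{Ke}.
\begin{enumerate}
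\item\label{it:uncompleted} Let $\La\ni\vp$ be a ring of definition of $\O(V)$. Then $\O(V\{|x|\le1\})$ is the completion of $\O(V)$ with respect to the subgroups $\vp^n\La[x]$. In particular, an element of $\O(V)$ that maps into the closure of the image of $\vp^n\La[x]$ already lies in $\vp^n\La[x]$. Also, $\O(V)$ has dense image, so a Weierstrass domain in a Weierstrass domain is a Weierstrass domain.
\item\label{it:steps} A rational subset $V(\frac{h_1}{h_0},\dots,\frac{h_r}{h_0})$ is a Weierstrass domain in $V\{|\vp^{-e}h_0|\ge1\}$ for $e\gg0$. So it is reached by finitely many steps, each replacing an affinoid $S$ by $S\{|h|\le1\}$ or $S\{|h|\ge1\}$ for some $h\in\O(S)$.
\item\label{it:compact} In a spectral space, if the intersection of a cofiltered family of quasi-compact opens misses a closed or constructible subset, then some member of the family misses it. We refer to this as {\it compactness}.
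\item\label{it:open} Continuous surjections of Banach $A$-modules are open. Consequently, $M\mapsto M\ta T$ preserves exact complexes of Banach $A$-modules.
\end{enumerate}
\end{rmk}

The next lemma is Tate's reduction to Laurent coverings; compare \cite[\S2.4]{KL}. It does not require sheafiness.

\begin{lemma}\label{lemma:tate} Let $V$ be the adic spectrum of a complete Huber pair over $(A,A^+)$. Let $\mathcal P$ be a property of rational subsets of $V$ that passes to smaller rational subsets and holds for some neighborhood of each point. Suppose that a rational subset $R$ has $\mathcal P$ whenever $R\{|g|\le1\}$ and $R\{|g|\ge1\}$ have $\mathcal P$ for some $g\in\O(R)$. Then $V$ has $\mathcal P$.
\end{lemma}
\begin{proof}
By \cite[Lemma 2.6]{H1}, there are $f_0,\dots,f_n$ generating the unit ideal such that each $V_i=V(\frac{f_0}{f_i},\dots,\frac{f_n}{f_i})$ has $\mathcal P$. Choose $e$ with $\max_i|f_i|>|\vp|^e$ everywhere, and cut $V$ successively along the functions $g=\vp^{-e}f_i$. On each piece, the maximum is attained among those $f_i$ for which the inequality $|f_i|\ge|\vp|^e$ was chosen. These are units, and we cut further along their ratios. Every resulting piece lies in some $V_i$, so it has $\mathcal P$. Now undo the cuts one at a time.
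\end{proof}

Let $x$ be a set of power-bounded elements in a complete Tate $A$-algebra $B$. The {\it ring of integral elements generated by $x$} is the integral closure of $A^+[x]+B^{\circ\circ}$ in $B$. An element $b$ lies in it if and only if $L(b)\in B^{\circ\circ}$ for some nonconstant monic polynomial $L$ over $A^+[x]$. Replacing $L$ by a power, we can make $L(b)$ arbitrarily small.

\begin{defn} Let $V=\Spa(B,B^+)$ be an affinoid over $Y$. A tuple $x$ in $B^+$ is a system of {\it coordinates} on $V$ if the map $A\ta T\to B$, $T\mapsto x$, is surjective and $B^+$ is the ring of integral elements generated by $x$. We write $A_0\ta x$ for the image of $A_0\ta T$. It is a ring of definition of $B$ by Remark~\ref{rmk:standard}(\ref{it:open}). \smallskip

For an open affinoid $U\subset V$, we write $U\Subset_YV$ if some coordinates on $V$ are topologically nilpotent in $\O(U)$.
\end{defn}

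If $x$ are coordinates on $V$, then $(x,h)$ are coordinates on $V\{|h|\le1\}$ and $(x,h^{-1})$ are coordinates on $V\{|h|\ge1\}$.

\begin{lemma}\label{lemma:coord} Let $x$ be coordinates on an affinoid $U$.
\begin{enumerate}
\item\label{it:perturb} If $y\equiv x$ modulo $\vp A_0\ta x$, then $y$ are coordinates on $U$ and $A_0\ta y=A_0\ta x$.
\item\label{it:powers} For any $N\ge1$, the elements $\vp^Nx_j$ and $x_j^N$ together are coordinates on $U$.
\item\label{it:cut} Suppose that $U$ is a Weierstrass domain in $V$, and that $x$ is the restriction of a tuple in $\O(V)$, also denoted by $x$. Then $U=V\{|x|,|\mu|\le1\}$ for a tuple $\mu$ in $\O(V)$ whose image in $\O(U)$ can be chosen arbitrarily small.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the map $A_0\ta T\to A_0\ta x$, $T\mapsto y$, is surjective modulo $\vp$, hence surjective. In (2), every element of $A\ta T$ is a finite sum $\sum_{\beta_j<N}T^\beta c_\beta(T_1^N,T_2^N,\dots)$ with $c_\beta\in A\ta T$. In both cases the ring of integral elements is clearly unchanged. For (3), write $U=V\{|h|\le1\}$. Choose monic polynomials $L_j$ over $A^+[x]\subset\O(V)$ such that $\mu_j=L_j(h_j)$ is small in $\O(U)$. The inequalities $|x|,|\mu|\le1$ force $|h|\le1$.
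\end{proof}

The following lemma spreads coordinates from a limit of Weierstrass domains to a finite stage.

\begin{lemma}\label{lemma:shrink} Let $V$ be an affinoid with coordinates $t$, and let $x^{(1)}\subset x^{(2)}\subset\cdots$ be tuples in $\O(V)$ with union $x$. Let $C$ be the separated completion of $\O(V)$ with respect to the subgroups $\vp^n\La$, where $\La=A_0\ta t[x]$. Suppose that $A[x]$ has dense image in $C$, and that $t$ lies in the ring of integral elements of $C$ generated by $x$. Then $x^{(m)}$ are coordinates on $V_m=V\{|x^{(m)}|\le1\}$ for all $m\gg0$.
\end{lemma}
\begin{proof}
Choose nonconstant monic polynomials $L_j$ over $A^+[x]$ with $L_j(t_j)\in\vp\La$. Adjoining finitely many elements of $A^+$ to $A_0$ does not change $C$, so we may assume that their coefficients lie in $A_0[x]$. Let $b$ run over the finitely many monomials $t^\beta$ with $\beta_j<\deg L_j$. By density, $b\in A[x]+\vp\La$. These relations involve only finitely many elements of $x$, so for $m\gg0$ they hold with $x^{(m)}$ in place of $x$. \smallskip

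The tuple $(t,x^{(m)})$ is a system of coordinates on $V_m$. View $\La_m=A_0\ta{t,x^{(m)}}$ as a module over $A_0\ta T$ via $T\mapsto x^{(m)}$. The monomials $b$ generate it modulo $\vp$, so they generate it by completeness. Let $E$ be the image of $A\ta T$ in $\O(V_m)$. Since $b\in E+\vp\La_m$, the finite module $M=\La_m/(\La_m\cap E)$ satisfies $M=\vp M$. Nakayama's lemma gives $M=0$, so $E=\O(V_m)$. Finally, $L_j(t_j)\in\vp\La_m$ shows that $t$ lies in the ring of integral elements generated by $x^{(m)}$.
\end{proof}

Recall that a module is {\it pseudo-coherent} if it has a possibly infinite resolution by finite free modules. By \cite[Tag 064Z]{St}, if a $Q$-algebra $Q'$ is pseudo-coherent as a $Q$-module, then a $Q'$-module is pseudo-coherent over $Q'$ if and only if it is so over $Q$. We call this {\it change of rings}.

\begin{defn}\label{defn:chart} A {\it chart} of $X$ is an open affinoid $V\subset X$ that admits coordinates for which $\O(V)$ is a pseudo-coherent $A\ta T$-module.
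\end{defn}

\begin{lemma}\label{lemma:charts} The ring of a chart is pseudo-coherent for every choice of coordinates. Rational subsets of charts and finite \'etale spaces over charts are charts.
\end{lemma}
\begin{proof}
Let $Q$ be a complete Tate ring, $S$ a variable, and $L\in Q^\circ[S]$ a monic polynomial. Division with remainder shows that $L$ is a nonzerodivisor in $Q\ta S$ and that $Q\ta S/(L)$ is finite free over $Q$. By change of rings, a $Q\ta S$-module killed by $L$ is pseudo-coherent over $Q\ta S$ if and only if it is so over $Q$. \smallskip

Now let $x$ be coordinates on $V$, and put $Q=A\ta T$. Any $b\in\O^+(V)$ satisfies $L(b)\in A_0\ta x$ for a nonconstant monic $L$ over $A^+[x]$, so it is a root of a monic polynomial over $Q^\circ$. Thus adding $b$ to the coordinates does not affect pseudo-coherence. Comparing two systems of coordinates with their union proves the first claim. If $V'\to V$ is finite \'etale, then $\O(V')$ is pseudo-coherent over $Q$. We obtain coordinates on $V'$ by adding to $x$ module generators that are scaled to be integral over $A^+\ta T$, and the same argument applies. \smallskip

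Finally, $\O(V)\ta S$ is pseudo-coherent over $Q\ta S$ by Remark~\ref{rmk:standard}(\ref{it:open}). By Lemma~\ref{lemma:regular}, the rings of $V\{|h|\le1\}$ and $V\{|h|\ge1\}$ are its quotients by a nonzerodivisor. We conclude by Remark~\ref{rmk:standard}(\ref{it:steps}).
\end{proof}

\begin{rmk}\label{rmk:examples} If $A$ is strongly noetherian and $X$ is locally of finite type over $Y$, then $X$ is covered by charts. In fact, every open affinoid is then topologically of finite type over $(A,A^+)$ by \cite[3.8.15]{H0}, so it is a chart. If $A$ is sousperfectoid, a smooth space over $Y$ is locally obtained from a polydisc by passing to rational subsets and finite \'etale covers \cite[\S IV.4]{FS}. So it is covered by charts by Lemma~\ref{lemma:charts}.
\end{rmk}

All the affinoids that we construct come from the following theorem, which is proved in Appendix~\ref{section:gluing}.

\begin{thm}\label{thm:gluing} Let $W_1,W_2\subset X$ be charts, and let $k\ge0$ and $N\ge1$. Let $x_i$ be tuples in $\O(W_i)$ of equal length, $g_1\in\O(W_1)$, and $g_2\in\O(W_2)^\times$. Suppose that
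\begin{enumerate}
\item[(a)] $(x_1,g_1)$ are coordinates on $W_1$, and $(x_2,\vp^kg_2,g_2^{-1})$ are coordinates on $W_2$;
\item[(b)] $W_1\cap W_2=W_1\{|g_1|\ge1\}=W_2\{|g_2|\le1\}$;
\item[(c)] $(x_1,g_1)\equiv(x_2,g_2)$ modulo $\vp^NA_0\ta{x_1,g_1,g_1^{-1}}$ in $\O(W_1\cap W_2)$.
\end{enumerate}
Put $\La_1=A_0\ta{x_1,g_1}$ and $\La_2=A_0\ta{x_2,\vp^kg_2,g_2^{-1}}$. Then $W=W_1\cup W_2$ is a chart. It has coordinates $(x,\vp^kg)$ such that $(x,g)\equiv(x_i,g_i)$ modulo $\vp^N\La_i$ on $W_i$ for $i=1,2$.
\end{thm}

\section{Overconvergence of Partially Proper Morphisms}

\begin{defn}\label{defn:pp} The quasi-separated space $X$ is {\it partially proper} over $Y$ if the following holds for every non-archimedean field $K$, open and bounded valuation subring $K^+$, and morphism $\Spa(K,K^+)\to Y$: each $Y$-morphism $\Spa(K,K^\circ)\to X$ extends uniquely to a $Y$-morphism $\Spa(K,K^+)\to X$. It is {\it proper} if it is also quasi-compact.
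\end{defn}

For locally finite type morphisms of locally noetherian analytic adic spaces, this is equivalent to Huber's definition by the valuative criteria of \cite[\S1.3]{H2}. \smallskip

For an open affinoid $U=\Spa(B,B^+)\subset X$, let $B^c$ be the integral closure of $A^++B^{\circ\circ}$ in $B$. Then $U^c=\Spa(B,B^c)\supset U$ is Huber's compactification of $U$ \cite[\S5.1]{H2}.

\begin{lemma}\label{lemma:closure} If $X$ is partially proper over $Y$, then the inclusion $U\subset X$ extends to a bijection from $U^c$ to the closure $\ov U$. It preserves completed residue fields with their valuation rings, and it matches the generizations of a point in $U^c$ with the generizations of its image in $X$.
\end{lemma}
\begin{proof}
The generizations of an analytic point with completed residue pair $(K,K^+)$ form the chain $\Spa(K,K^+)$, and they all have completed residue field $K$. The rank one generization of a point $z\in U^c$ lies in $U$. So Definition~\ref{defn:pp} gives a unique point of $X$ with the same rank one generization and the same valuation ring as $z$. This defines an injection $U^c\to\ov U$ that is compatible with generizations. Since $X$ is quasi-separated, any $v\in\ov U$ is a specialization of a point of $U$. If $(K,K^+)$ is the completed residue pair of $v$, the resulting map $B\to K$ sends $B^c$ to $K^+$. So $v$ comes from $U^c$.
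\end{proof}

For a tuple $f$, we write $f^{[m]}$ for the tuple of all $\vp f^\alpha$, where $\alpha$ runs over the multi-indices of total degree between $1$ and $m$. The condition $|f^{[m]}|\le1$ says that $|\vp f_j^m|\le1$ for all $j$.

\begin{thm}\label{thm:main} Let $X$ be partially proper over $Y$ and covered by charts, and let $U\subset X$ be a chart. Then every open neighborhood of $\ov U$ contains a chart $V\supset\ov U$ with coordinates of the form $f^{[m]}$ such that $U=V\{|f|\le1\}$. In particular, $U$ is a Weierstrass domain in $V$ and $U\Subset_YV$.
\end{thm}
\begin{proof}
{\it Step 0. We set up an induction over the rational subsets of $U^c$}: We identify $U^c$ with $\ov U$ as a set; we will not need to compare their topologies. For a rational subset $R\subset U^c$, the set $R_U=R\cap U$ is rational in $U$, and $\O(R)=\O(R_U)$. A function $b$ on an open $V\subset X$ containing $R$ thus restricts to an element of $\O(R)$. By Lemma~\ref{lemma:closure}, the two meanings of $|b(z)|$ for $z\in R$ agree. \smallskip

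We say that a chart $V$ is {\it adapted} to $R$ if $R\subset V$ and $R_U$ is a Weierstrass domain in $V$. Suppose only that $R\subset V$ and that $R_U=V(\frac{h_1}{h_0},\dots,\frac{h_r}{h_0})$ is rational in $V$. Then $V\{|\vp^{-e}h_0|\ge1\}$ is adapted to $R$ as soon as $\vp^e/h_0$ is topologically nilpotent in $\O(R)$. In particular, the property of having an adapted chart passes to smaller rational subsets. We will apply Lemma~\ref{lemma:tate} to this property. \smallskip

A {\it frame} of $R$ is a pair $(s;f)$ of tuples in $\O(R)$ such that $\O^+(R)$ is the ring of integral elements generated by $s$, and $(s,f)$ are coordinates on $R_U$. Frames exist: take for $s$ the fractions defining $R$, and for $f$ any coordinates on $U$. By Lemma~\ref{lemma:coord}(\ref{it:perturb}), a frame remains a frame after a change by elements of $\vp A_0\ta{s,f}$. \medskip

{\it Step 1. Every $z\in U^c$ has a rational neighborhood with an adapted chart}: Choose a chart $W\ni z$ with coordinates $t$. Let $G$ be the chain of generizations of $z$. By Lemma~\ref{lemma:closure}, it is the intersection of the rational neighborhoods of $z$ in $U^c$, and also of those in $W$. \smallskip

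The set $U\setminus W$ is constructible in $U^c$ and misses $G$. So $R_U\subset W$ for some rational neighborhood $R$ of $z$ in $U^c$. Replace $R$ by $R\{|t|\le1\}$, which still contains $z$. Then restriction is a map of pairs $(\O(W),\O^+(W))\to(\O(R),\O^+(R))$. By the uniqueness in Definition~\ref{defn:pp}, we have $R\subset W$, and this inclusion is induced by the map of pairs. \smallskip

The set $R_U$ is a finite union of rational subsets of $W$. As $G$ is a chain, one of them, say $S$, contains $G\cap R_U$. The constructible subset $R_U\setminus S$ of $W$ misses $G$, so it misses a rational neighborhood $V$ of $z$ in $W$. Now $R'=R\cap V$ is a rational neighborhood of $z$ in $U^c$, and $R'_U=S\cap V$ is rational in $V$. So $R'$ has an adapted chart by Step 0. \medskip

{\it Step 2. We describe small adapted charts}: Let $V$ be adapted to $R$, and let $s,f$ be tuples in $\O(V)$ that restrict to a frame of $R$. We claim that, after replacing $V$ by a Weierstrass domain containing $R$, the charts $V_m=V\{|s|,|f^{[m]}|\le1\}$ have the following properties:
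\begin{enumerate}
\item[(i)] $R_U=V_m\{|f|\le1\}$ for all $m$;
\item[(ii)] $\bigcap_mV_m=R$;
\item[(iii)] $(s,f^{[m]})$ are coordinates on $V_m$ for $m\gg0$.
\end{enumerate}

Lemma~\ref{lemma:coord}(\ref{it:cut}) gives a tuple $\mu$, topologically nilpotent in $\O(R)$, with $R_U=V\{|s|,|f|,|\mu|\le1\}$. We replace $V$ by $V\{|\mu|\le1\}$. Then $R_U=V\{|s|,|f|\le1\}$, which gives (i). \smallskip

The entries of $f^{[m]}$ are topologically nilpotent in $\O(R)$, so $R\subset V_m$. Conversely, let $v\in\bigcap_mV_m$ have completed residue pair $(K,K^+)$. Then $s$ and $f$ are power-bounded in $K$, so the rank one generization of $v$ lies in $R_U$. The map $\O(R)\to K$ sends $A^+$ and $s$, and hence $\O^+(R)$, to $K^+$. Thus $v\in R$, which proves (ii). \smallskip

For (iii), we apply Lemma~\ref{lemma:shrink} with $x^{(m)}=(s,f^{[m]})$ and any coordinates $t$ on $V$. Its ring $\La$ satisfies
\[
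\vp A_0\ta t[s,f]\subset\La\subset A_0\ta t[s,f],
\]
so $C=\O(R)$ by Remark~\ref{rmk:standard}(\ref{it:uncompleted}). The ring $A[s,f]$ is dense in $C$, and $t$ lies in $\O^+(R)$ because $R\subset V$. So the lemma applies. \medskip

{\it Step 3. If $R_1=R\{|g|\le1\}$ and $R_2=R\{|g|\ge1\}$ have adapted charts $V^1$ and $V^2$, then $R$ has an adapted chart}: Fix a frame $(s;f)$ of $R$ and $k\ge0$ with $\vp^kg\in\O^+(R)$. Then
\[
(s,g;f),\qquad(s,\vp^kg,g^{-1};f),\qquad(s,g,g^{-1};f)
\]
are frames of $R_1$, $R_2$ and $R_{12}=R_1\cap R_2$. Let $\Gamma_1,\Gamma_2,\Gamma_{12}$ be the corresponding rings of definition $A_0\ta{\cdots}$. Both $\Gamma_1$ and $\Gamma_2$ map to $\Gamma_{12}$. \smallskip

Since $\O(V^i)$ is dense in $\O(R_i)$, we can choose tuples $s_i,f_i$ and an element $g_i$ in $\O(V^i)$ with
\[
(s_i,g_i,f_i)\equiv(s,g,f)\pmod{\vp^2\Gamma_i}.
\]
The differences have absolute value at most $|\vp|$ on all of $R_i$, because $\vp\Gamma_i\subset\O^+(R_i)$. We replace $V^2$ by $V^2\{|g_2|\ge1\}$, so that $g_2$ is a unit. As $g^{-1}\in\Gamma_2$, we have $g_2^{-1}\equiv g^{-1}$ modulo $\vp^2\Gamma_2$. Therefore $(s_1,g_1;f_1)$ and $(s_2,\vp^kg_2,g_2^{-1};f_2)$ restrict to frames of $R_1$ and $R_2$. Step 2 gives charts $V^1_m$ and $V^2_m$. We check that, for $m\gg0$, they satisfy the hypotheses of Theorem~\ref{thm:gluing} with $x_i=(s_i,f_i^{[m]})$ and $N=1$. Hypothesis (a) is (iii). \smallskip

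For (b), let $\delta$ be the tuple $(s_2-s_1,g_2-g_1,f_2-f_1)$. Then $\Omega=(V^1\cap V^2)\{|\delta|\le|\vp|\}$ is an open neighborhood of $R_{12}$ in $X$. By (ii), each of the three decreasing sequences of quasi-compact opens
\[
V^1_m\cap V^2_m,\qquad V^1_m\{|g_1|\ge1\},\qquad V^2_m\{|g_2|\le1\}
\]
has intersection $R_{12}$. By compactness, all three lie in $\Omega$ for $m\gg0$. On $\Omega$, each of the conditions $|s_i|\le1$, $|f_i^{[m]}|\le1$, $|g_i|\le1$, $|g_i|\ge1$ is independent of $i$. So the three sets coincide. We denote this set by $V^{12}_m$. \smallskip

For (c), fix $m_0$ such that (a) and (b) hold for $m\ge m_0$, and put
\[
\La_m=A_0\ta{s_1,f_1^{[m]},g_1,g_1^{-1}}\subset\O(V^{12}_m).
\]
By (i), $R_{12}\cap U=V^{12}_{m_0}\{|f_1|\le1\}$. The closure of the image of $\La_{m_0}[f_1]$ in $\O(R_{12})$ is $A_0\ta{s_1,g_1,g_1^{-1},f_1}$, which equals $\Gamma_{12}$ by Lemma~\ref{lemma:coord}(\ref{it:perturb}). The entries of $\delta$ map to $\vp^2\Gamma_{12}$, so Remark~\ref{rmk:standard}(\ref{it:uncompleted}) shows that they lie in $\vp^2\La_{m_0}[f_1]$. Only finitely many monomials in $f_1$ occur in them. Hence they lie in $\vp\La_m$ for all $m\gg0$. For such $m$ and any $\alpha$ of total degree at most $m$, we get
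\[
\vp f_2^\alpha-\vp f_1^\alpha=\sum_{0\ne\beta\le\alpha}\binom{\alpha}{\beta}\,\vp f_1^{\alpha-\beta}\,(f_2-f_1)^\beta\in\vp\La_m.
\]
This proves (c). \smallskip

Thus $W=V^1_m\cup V^2_m$ is a chart containing $R$. Its coordinates include a tuple $y$ with $|y-\vp f_i|\le|\vp|$ on $V^i_m$. By (i),
\[
W\{|y/\vp|\le1\}=V^1_m\{|f_1|\le1\}\cup V^2_m\{|f_2|\le1\}=R_U.
\]
So $W$ is adapted to $R$. \medskip

{\it Step 4. We finish the proof}: By Steps 0, 1, 3 and Lemma~\ref{lemma:tate}, there is a chart $V$ adapted to $U^c$. By density and Lemma~\ref{lemma:coord}(\ref{it:perturb}), some tuple $f$ in $\O(V)$ restricts to coordinates on $U$. Then $(\emptyset;f)$ is a frame of $U^c$. For $m\gg0$, the chart $V_m$ of Step 2 has all the required properties; it lies in the given neighborhood of $\ov U$ by (ii) and compactness.
\end{proof}

\begin{cor}\label{cor:kiehl} Let $\pi\colon X\to S$ be a locally finite type morphism of locally noetherian analytic adic spaces. Then $\pi$ is partially proper (resp.\ proper) if and only if it is separated and, for every strongly noetherian Tate affinoid open $Y\subset S$, the space $\pi^{-1}(Y)$ has affinoid coverings (resp.\ finite affinoid coverings) $\{U_i\}$ and $\{V_i\}$ with $U_i\Subset_YV_i$. It is enough to have such coverings for the members $Y$ of one covering of $S$.
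\end{cor}
\begin{proof}
Huber's conditions are local on $S$ and include separatedness, so we may assume that $S=Y$ and that $\pi$ is separated. The forward implication follows from Remark~\ref{rmk:examples} and Theorem~\ref{thm:main}. Conversely, separatedness gives the uniqueness in Definition~\ref{defn:pp}. A morphism $\Spa(K,K^\circ)\to X$ factors through some $U_i$. Suitable coordinates on $V_i$ then map to $K^{\circ\circ}\subset K^+$, so $\O^+(V_i)$ maps to $K^+$. This gives the extension.
\end{proof}

\section{Stein Neighborhoods of Closed Subspaces}

In this section, $A$ is strongly noetherian and $X$ is locally of finite type over $Y$. We fix a Zariski-closed subspace $Z\subset X$ with coherent ideal $\I$. We use freely that global sections give an exact equivalence between coherent sheaves on a strongly noetherian Tate affinoid and finite modules \cite[\S1.4]{Ke}. If $V$ is a chart of $X$, then $V\cap Z$ is a chart of $Z$ with ring $\O(V)/\I(V)$, and coordinates restrict to coordinates.

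\begin{defn} A chart $R$ of $Z$ is a {\it trace} if $R=V\cap Z$ for a chart $V$ of $X$.
\end{defn}

\begin{lemma}\label{lemma:tubes} Let $V$ be a chart, $h$ a tuple generating $\I(V)$, and $y$ a tuple in $\O(V)$ lifting coordinates on $R=V\cap Z$. Let $c$ be either $1$ or a unit whose inverse is an entry of $y$. Put $u^{(m)}=((c/\vp)^ah)_{0\le a\le m}$. Then the charts $V_m=V\{|y|,|u^{(m)}|\le1\}$ have intersection $R$, and $(y,u^{(m)})$ are coordinates on $V_m$ for $m\gg0$.
\end{lemma}
\begin{proof}
We have $R\subset V_m\subset V\{|h|\le|\vp|^m\}$, which gives the first claim. For the second, we apply Lemma~\ref{lemma:shrink}. Its ring $\La$ contains $\vp^{-a}h$ for all $a$, so $\La=A_0\ta t[y]+\I(V)$. This is the preimage of a ring of definition of $\O(R)$. Hence $C=\O(R)$, and the hypotheses hold because $y$ lifts coordinates on $R$.
\end{proof}

The next lemma prolongs a chart along $Z$ while keeping a prescribed part of it unchanged.

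\begin{lemma}\label{lemma:extend} Let $R$ be a chart of $Z$ with coordinates $(\xi,\vp^k\gamma)$, where $\gamma\in\O(R)$ and $k\ge0$. Suppose that $R_2=R\{|\gamma|\ge1\}$ is a trace. Suppose also that $R_1=R\{|\gamma|\le1\}$ equals $W\cap Z$ for a chart $W$ with coordinates $(x_1,g_1)$ lifting $(\xi,\gamma)$. Put $D=W\{|g_1|\le|\vp|\}$. Then there is a chart $W'$ such that
\begin{enumerate}
\item $W'\cap Z=R$, and $D$ is a Weierstrass domain in $W'$;
\item $W'$ has coordinates $(x,u,w)$ that lift $(\xi,0,\vp^k\gamma)$ and satisfy $|x-x_1|,|u|,|w|\le|\vp|$ on $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\it Step 1. We choose the two charts to be glued}: The map $\O(R)\to\O(R_1)\times\O(R_2)$ is a topological embedding. So there is $N\ge1$ with the following property: a function on $R$ that lies in $\vp^NA_0\ta{\xi,\gamma}$ on $R_1$ and in $\vp^NA_0\ta{\xi,\vp^k\gamma,\gamma^{-1}}$ on $R_2$ lies in $\vp A_0\ta{\xi,\vp^k\gamma}$. \smallskip

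Write $R_2=V\cap Z$ and lift $(\xi,\gamma)$ to $(x_2,g_2)$ on $V$. We replace $V$ by $V\{|g_2|\ge1\}$, so that $g_2$ is a unit. Choose generators of $(\I/\I^2)(R)$, and lift their restrictions to tuples $h_1$ in $\I(W)$ and $h_2$ in $\I(V)$. Append generators of $\I(W)^2$ to $h_1$ and as many zeros to $h_2$, and then do the same with the roles reversed. Now $h_1$ generates $\I(W)$, $h_2$ generates $\I(V)$, and $h_1\equiv h_2$ modulo $\I^2$ on $W\cap V$. After multiplying both tuples by a power of $\vp$, we have $|h_1|\le|\vp|$ on $W$. Put $u_i^{(m)}=((g_i/\vp)^ah_i)_{0\le a\le m}$ and
\[
W^1_m=W\{|u_1^{(m)}|\le1\},\qquad W^2_m=V\{|x_2|,|\vp^kg_2|,|g_2^{-1}|,|u_2^{(m)}|\le1\}.
\]
Then $W^i_m\cap Z=R_i$. Moreover, $|u_1^{(m)}|\le|\vp|$ on $D$, so $D\subset W^1_m$ for all $m$. \medskip

{\it Step 2. For $m\gg0$, Theorem~\ref{thm:gluing} applies to the tuples $(x_i,u_i^{(m)})$ and the functions $g_i$}: Hypothesis (a) is clear for $W^1_m$, and follows from Lemma~\ref{lemma:tubes} for $W^2_m$. Each of the three decreasing sequences
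\[
W^1_m\cap W^2_m,\qquad S_m=W^1_m\{|g_1|\ge1\},\qquad W^2_m\{|g_2|\le1\}
\]
has intersection $R_1\cap R_2$. For the middle one, this holds because $|h_1|\le|\vp|^m$ on $S_m$. Choose $m_0$ with $S=S_{m_0}\subset V$. On $S$ we can write $h_2=(1+E)h_1$ for a matrix $E$ with entries in $\I(S)$. Let $\delta$ be the tuple in $\I(S)$ formed by the entries of $E$, $x_2-x_1$ and $g_2-g_1$. \smallskip

For $m\gg0$, the three sets lie in the neighborhood $\Omega=S\{|\delta|\le|\vp|\}$ of $R_1\cap R_2$. On $\Omega$ we have $|g_i|=1$ and $|x_i|\le1$, and the entries of $h_1$ and of $h_2$ have the same maximal absolute value. So all three sets equal $\Omega\{|h_1|\le|\vp|^m\}$. This gives (b). \smallskip

For $m\ge m_0$, the ring $\La_m=A_0\ta{x_1,u_1^{(m)},g_1,g_1^{-1}}\subset\O(S_m)$ contains $\vp^{-m}h_1$. It also contains the image of the ring of definition $\La_{m_0}$ of $\O(S)$. Since $h_1$ generates $\I(S)$, the entries of $\delta$ lie in $\vp^N\La_m$ for $m\gg0$. Now (c) follows from the identity
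\[
(g_2/\vp)^ah_2=(g_2/g_1)^a(1+E)\,(g_1/\vp)^ah_1.
\]

{\it Step 3. We adjust the coordinates}: We obtain a chart $W'=W^1_m\cup W^2_m$ with $W'\cap Z=R$ and coordinates $(x,u,w)$, where $w=\vp^kg$. The congruences of Theorem~\ref{thm:gluing} show that $D=W'\{|g|\le|\vp|\}$ and that the inequalities in (2) hold. By the choice of $N$, the restriction of $(x,u,w)$ to $R$ is congruent to $(\xi,0,\vp^k\gamma)$ modulo $\vp A_0\ta{\xi,\vp^k\gamma}$. So $A_0\ta{x,u,w}$ maps onto $A_0\ta{\xi,\vp^k\gamma}$ by Lemma~\ref{lemma:coord}(\ref{it:perturb}). Hence we can change $(x,u,w)$ by elements of $\vp A_0\ta{x,u,w}$ to get exact lifts. They are still coordinates, and the inequalities persist.
\end{proof}

\begin{thm}\label{thm:affinoid} Every chart of $Z$ is a trace. In particular, if $Z$ is affinoid, then it has a fundamental system of affinoid open neighborhoods in $X$.
\end{thm}
\begin{proof}
We apply Lemma~\ref{lemma:tate} to the given chart and the property of being a trace. Functions on $V\cap Z$ lift to $V$, so this property passes to rational subsets by Remark~\ref{rmk:standard}(\ref{it:steps}). It holds near each point, since a point in the intersection of two open affinoids has a neighborhood that is rational in both. \smallskip

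Now suppose that $R\{|\gamma|\le1\}$ and $R\{|\gamma|\ge1\}$ are traces. Choose coordinates $\xi$ on $R$ and $k\ge0$ with $\vp^k\gamma\in\O^+(R)$. By Lemma~\ref{lemma:tubes} with $c=1$, we have $R\{|\gamma|\le1\}=W\cap Z$ for a chart $W$ with coordinates lifting $(\xi,0,\gamma)$. Lemma~\ref{lemma:extend}, with $(\xi,0)$ in place of $\xi$, shows that $R$ is a trace. \smallskip

For the last claim, $Z$ is a chart by Remark~\ref{rmk:examples}, and we may replace $X$ by any open neighborhood of $Z$.
\end{proof}

\begin{defn} An adic space locally of finite type over $Y$ is {\it Stein over $Y$} if it is a union of charts $Z_1\subset Z_2\subset\cdots$ such that $Z_n$ is a Weierstrass domain in $Z_{n+1}$ and $Z_n\Subset_YZ_{n+1}$.
\end{defn}

\begin{rmk} By Lemma~\ref{lemma:coord}(\ref{it:powers}), it is equivalent to ask that $Z_n=Z_{n+1}\{|x|\le|\vp|^k\}$ for some coordinates $x$ on $Z_{n+1}$ and some $k\ge1$. Over a field, this is Kiehl's definition \cite{Ki2}.
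\end{rmk}

\begin{lemma}\label{lemma:stein-step} Let $Z'\Subset_YZ''$ be charts of $Z$ such that $Z'$ is a Weierstrass domain in $Z''$. Let $W$ be a chart with coordinates $t$ and $W\cap Z=Z'$, and put $K=W\{|t|\le|\vp|\}$. Then $K$ is a Weierstrass domain in a chart $W'$ such that $W'\cap Z=Z''$ and $W'$ has coordinates $t'$ with $|t'|\le|\vp|$ on $K\cup Z'$.
\end{lemma}
\begin{proof}
We may change $t$ by elements of $\vp A_0\ta t$, or append such elements to $t$, without changing $K$ or $A_0\ta t$. The image of $\vp A_0\ta t$ in $\O(Z')$ is open. So, by density, we may assume that $t$ lifts the restriction of a tuple $\tau=(\tau_1,\dots,\tau_l)$ in $\O(Z'')$. By Lemma~\ref{lemma:coord}(\ref{it:cut}), we may also assume that $Z'=Z''\{|\tau|\le1\}$. By Lemma~\ref{lemma:coord}(\ref{it:powers}), there are coordinates $\sigma$ on $Z''$ whose restriction to $Z'$ lifts to a tuple $s$ in $\vp A_0\ta t$. Choose $k\ge1$ such that $\vp^k\tau$ lies in $\O^+(Z'')$. For $0\le j\le l$, the chart $R^j=Z''\{|\tau_{j+1}|,\dots,|\tau_l|\le1\}$ has coordinates
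\[
\theta^j=(\sigma,\vp^k\tau_1,\dots,\vp^k\tau_j,\tau_{j+1},\dots,\tau_l).
\]

We construct charts $W^j$ with $W^j\cap Z=R^j$ that contain $K$ as a Weierstrass domain. Each will have coordinates that lift $\theta^j$, padded with zeros, and are bounded by $|\vp|$ on $K$. Start with $W^0=W$ and the coordinates $(s,t)$. Given $W^{j-1}$, apply Lemma~\ref{lemma:extend} with $R=R^j$, $\gamma=\tau_j$, and $\xi$ the remaining entries of the padded tuple $\theta^{j-1}$. The set $R_2$ is a trace by Theorem~\ref{thm:affinoid}. The set $K$ is contained in $D$, so it is a Weierstrass domain in $D$. Hence the resulting chart $W^j$ has the required properties. Finally, $|\theta^l|\le|\vp|$ on $Z'$, so $W'=W^l$ works.
\end{proof}

\begin{thm}\label{thm:stein} If $Z$ is Stein over $Y$, then it has a fundamental system of open neighborhoods in $X$ that are Stein over $Y$.
\end{thm}
\begin{proof}
Since we may shrink $X$, it is enough to find one such neighborhood. Write $Z=\bigcup_nZ_n$ as in the definition. We construct charts $W_n$ with $W_n\cap Z=Z_n$ and coordinates $t_n$, and we put $K_n=W_n\{|t_n|\le|\vp|\}$. Theorem~\ref{thm:affinoid} provides $W_1$, and $t_1$ is arbitrary. Given $(W_n,t_n)$, Lemma~\ref{lemma:stein-step} provides $W_{n+1}$, which contains $K_n$ as a Weierstrass domain. By Lemma~\ref{lemma:coord}(\ref{it:powers}) with $N=2$, we can choose $t_{n+1}$ with $|t_{n+1}|\le|\vp|^2$ on $K_n\cup Z_n$. \smallskip

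Then $K_{n+1}$ contains $Z_n$, and it contains $K_n$ as a Weierstrass domain. Its coordinates $(t_{n+1},t_{n+1}/\vp)$ are bounded by $|\vp|$ on $K_n$, so $K_n\Subset_YK_{n+1}$. Therefore $\bigcup_nK_n$ is an open neighborhood of $Z$ that is Stein over $Y$.
\end{proof}

\appendix
\section{Gluing of Charts}\label{section:gluing}

Here we prove Theorem~\ref{thm:gluing}; the ring $A$ is again any sheafy Tate ring. The two lemmas below are variants of known results. The first is essentially contained in \cite[Theorem 1.2.7]{Ke}. The second is Kiehl's gluing argument \cite{Ki2}, which was extended to Banach rings in \cite[\S2.7]{KL} and to pseudo-coherent modules by Kedlaya and Liu (see \cite[\S1.4]{Ke}). We include proofs because we do not assume that $A\ta T$ is sheafy. \smallskip

For a complete Tate $A$-algebra $B$ and $h\in B$, we write $B\ta h$ and $B\ta{h^{-1}}$ for the rational localizations given by $|h|\le1$ and $|h|\ge1$. They are the quotients of $B\ta S$ by the closures of the ideals $(S-h)$ and $(1-hS)$.

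\begin{lemma}\label{lemma:regular} Suppose that $B\to B\ta h\times B\ta{h^{-1}}$ is a topological embedding, as is the case when $B$ is sheafy. Then $S-h$ and $1-hS$ are nonzerodivisors in $B\ta S$, and each generates a closed ideal.
\end{lemma}
\begin{proof}
Let $a=\sum a_nS^n\in B\ta{S,S^{-1}}$ and write $(S-h)a=\sum c_nS^n$, so that $c_n=a_{n-1}-ha_n$. Then
\[
a_n=\sum_{j\ge0}h^jc_{n+1+j}\ \text{ in }B\ta h,\qquad a_n=-\sum_{j\ge0}h^{-j-1}c_{n-j}\ \text{ in }B\ta{h^{-1}}.
\]
Fix a ring of definition $B_0$. By the hypothesis, there is $e$, independent of $a$, such that all $a_n$ lie in $B_0$ whenever all $c_n$ lie in $\vp^eB_0$. So multiplication by $S-h$ is a topological embedding of $B\ta{S,S^{-1}}$ into itself. The same holds for $1-hS^{-1}=S^{-1}(S-h)$. Now restrict these maps to the complete subrings $B\ta S$ and $B\ta{S^{-1}}$, respectively.
\end{proof}

Let $Q=A\ta T$ be a Tate algebra in finitely many variables, $Q_0=A_0\ta T$, and $k\ge0$. Let $P=Q\ta{\vp^kG}$ be the Tate algebra over $Q$ in the variable $\vp^kG$. Its localizations at $|G|\le1$, $|G|\ge1$ and $|G|=1$ are the rings of Laurent series
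\[
P_1=Q\ta G,\qquad P_2=Q\ta{\vp^kG,G^{-1}},\qquad P_{12}=Q\ta{G,G^{-1}}.
\]
Comparing coefficients shows that $0\to P\to P_1\oplus P_2\to P_{12}\to0$ is exact, that $P_2$ is dense in $P_{12}$, and that Lemma~\ref{lemma:regular} applies to $h=G$ in each of $P$, $P_1$ and $P_2$.

\begin{defn} A {\it gluing datum} consists of pseudo-coherent $P_i$-modules $M_i$ for $i=1,2$, a $P_{12}$-module $M_{12}$, and isomorphisms $M_i\otimes^{\mathbf L}_{P_i}P_{12}\simeq M_{12}$. Its {\it module of sections} is the kernel $M$ of the difference map $M_1\oplus M_2\to M_{12}$.
\end{defn}

\begin{lemma}\label{lemma:modules} For any gluing datum, the difference map is surjective, $M$ generates $M_1$ and $M_2$, and $M$ is a pseudo-coherent $P$-module.
\end{lemma}
\begin{proof}
First, a matrix $H\equiv1$ modulo $\vp Q_0\ta{G,G^{-1}}$ factors as $H=H_2^{-1}H_1$ with $H_i$ invertible over $P_i$. Indeed, write $H=1+\vp^n(a_1+a_2)$ with $a_1$ over $Q_0\ta G$ and $a_2$ over $Q_0\ta{G^{-1}}$. Then $(1-\vp^na_2)H(1-\vp^na_1)\equiv1$ modulo $\vp^{2n}$, and we iterate. \smallskip

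Let $u$ and $v$ be columns of generators of $M_1$ and $M_2$. In $M_{12}$ we have $u=Ev$ and $v=Fu$ for matrices $E,F$ over $P_{12}$. Choose $E'$ over $P_2$ so close to $E$ that $H=1+(E'-E)F$ factors as above. Then $E'v=Hu$, so $H_1u=H_2E'v$. Thus the entries of $w=(H_1u,H_2E'v)$ lie in $M$. They generate $M_1$, and hence $M_{12}$. As $P_{12}=P_1+P_2$, the difference map is surjective. The image of any $m\in M_2$ in $M_{12}$ has the form $(c_1+c_2)w$ with rows $c_i$ over $P_i$. Then $(c_1w,m-c_2w)\in M$, so $M$ also generates $M_2$. \smallskip

We can therefore choose $P^r\to M$ such that both maps $P_i^r\to M_i$ are surjective. Their kernels, together with the kernel of $P_{12}^r\to M_{12}$, form another gluing datum. Let $M'$ be its module of sections. Its difference map is surjective, so the snake lemma gives an exact sequence $0\to M'\to P^r\to M\to0$. Repeating this with $M'$, and so on, resolves $M$ by finite free modules.
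\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
Put $W_{12}=W_1\cap W_2$ and $B_*=\O(W_*)$ for $*\in\{1,2,12\}$. \smallskip

{\it Step 1. We make the coordinates global}: Let $\La_{12}=A_0\ta{x_1,g_1,g_1^{-1}}$. By (c), $g_2$ is a unit of $\La_{12}$, so $\La_2$ maps to $\La_{12}$. The $A_0$-module $\La_{12}/\vp$ is spanned by the monomials $x_1^\alpha g_1^j$ with $j\in\mathbf Z$. Those with $j\ge0$ come from $\La_1$. Those with $j<0$ are congruent to the monomials $x_2^\alpha g_2^j$, which come from $\La_2$. By completeness, $\La_1\oplus\La_2\to\La_{12}$ is surjective. \smallskip

So, by (c), we can change $(x_i,g_i)$ by elements of $\vp^N\La_i$ to make them glue to functions $(x,g)$ on $W$. On $W_2$ we have $g\in g_2(1+\vp\La_2)$, so $g$ is a unit and $g^{-1}\equiv g_2^{-1}$ modulo $\vp\La_2$. By Lemma~\ref{lemma:coord}(\ref{it:perturb}), hypothesis (a) holds for $(x,g)$. By (b), $W_1=W\{|g|\le1\}$ and $W_2=W\{|g|\ge1\}$. \medskip

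{\it Step 2. The ring $B=\O(W)$ is a pseudo-coherent quotient of $P$}: Sending $(T,G)$ to $(x,g)$ gives compatible surjections $P_*\to B_*$. Let $I_*$ be their kernels. By Lemma~\ref{lemma:charts}, $B_1$ is pseudo-coherent over $P_1$, and $B_2$ is pseudo-coherent over $P\ta S$ with $S\mapsto g^{-1}$. The ring $P_2$ is the quotient of $P\ta S$ by a nonzerodivisor, so $B_2$ is pseudo-coherent over $P_2$ by change of rings. \smallskip

Choose a resolution $F_\bullet\to B_i$ by finite free $P_i$-modules. Then $F_\bullet\ta S\to B_i\ta S$ is again a resolution. By Lemma~\ref{lemma:regular}, the element $1-GS$ for $i=1$, or $S-G$ for $i=2$, acts injectively on every term, including $B_i\ta S$. Taking cokernels shows that $F_\bullet\otimes_{P_i}P_{12}$ resolves $B_{12}$. Hence $(B_1,B_2,B_{12})$ and $(I_1,I_2,I_{12})$ are gluing data. Let $I\subset P$ be the module of sections of the latter. Lemma~\ref{lemma:modules} and the snake lemma show that $B=P/I$, that $I$ is pseudo-coherent, and that $IP_i=I_i$. The identification $B=P/I$ is topological by Remark~\ref{rmk:standard}(\ref{it:open}). \medskip

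{\it Step 3. The space $W$ is affinoid}: Let $B^+$ be the ring of integral elements generated by $(x,\vp^kg)$, and put $W'=\Spa(B,B^+)$. Since $IP_i=I_i$, we have $B\ta g=B_1$ and $B\ta{g^{-1}}=B_2$. The rings of integral elements match by (a). So $W\to W'$ is a homeomorphism that identifies the structure presheaves over $W_1$ and over $W_2$. It remains to show that
\[
0\to\O_{W'}(R)\to\O_X(R\cap W_1)\oplus\O_X(R\cap W_2)\to\O_X(R\cap W_{12})\to0
\]
is exact for every rational subset $R\subset W'$. Indeed, this gives a topological isomorphism $\O_{W'}(R)\simeq\O_X(R)$. \smallskip

The sequence is exact for $R=W'$ by Step 1. By Remark~\ref{rmk:standard}(\ref{it:steps}), it suffices to pass from $R$ to $R\{|h|\le1\}$ or $R\{|h|\ge1\}$ for $h\in\O_{W'}(R)$. Apply $M\mapsto M\ta S$ to the sequence for $R$, and divide by $S-h$ or $1-hS$. By Lemma~\ref{lemma:regular}, this element acts injectively on the last term, so the sequence stays exact. By the same lemma, the last two terms become the required ones. The first term injects continuously into a separated module, so the ideal by which we divided $\O_{W'}(R)\ta S$ is closed. Hence the first term is also the required one. \smallskip

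Thus $W\simeq W'$ is affinoid with coordinates $(x,\vp^kg)$, and it is a chart by Step 2.
\end{proof}

\end{document}
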